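\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,indentfirst}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\fin}{\ \rule{1.5mm}{2.5mm}\medskip}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Sections of finite $p$-groups\\ with trivial Schur multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p\ge5$ be a prime. We prove that every finite $p$-group is a section of a finite two-generator $p$-group with trivial Schur multiplier. In particular, for fixed $p$, the $p$-groups with trivial multiplier have unbounded rank and satisfy no common law. The construction starts from a subgroup of the Nottingham group, due to Ershov, which we show to contain all finite $p$-groups. We keep two of its relators, whose leading terms are the affine Serre relations, and twist one of them far down the lower central series. Two identities between the leading terms force the twisted presentation to define a nilpotent pro-$p$ group. A further, random, twist makes the group finite.
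\end{abstract}

\section{Introduction}

A non-cyclic two-generator finite $p$-group $G$ has trivial Schur multiplier $M(G)=H_2(G,\Z)$ exactly when it admits a balanced pro-$p$ presentation
\begin{equation}\label{pres}
G=G(\rho_1,\rho_2):=F/\langle\!\langle\rho_1,\rho_2\rangle\!\rangle ,
\end{equation}
where $F$ is the free pro-$p$ group on $x,y$ and the double brackets denote the closed normal closure. Indeed, the minimal numbers $d(G)$ and $r(G)$ of generators and pro-$p$ relations of any finite $p$-group satisfy
\begin{equation}\label{mult}
r(G)-d(G)=d(M(G)),
\end{equation}
see \cite[Chapter I, \S4]{Se}.

The condition $M(G)=0$ is very restrictive. By the Golod--Shafarevich inequality $r>d^2/4$, it implies $d(G)\le3$. For odd $p$, B. Eick has shown in \cite{Ei} that only finitely many $p$-groups of each coclass satisfy it. It is an old problem to decide how complicated a group with so few relations can be. For abstract presentations, questions of this kind make up Problem 8.12 of \cite{Ko}; for background on multipliers and $p$-groups, see \cite{Wi} and \cite{Ma}.

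The derived length is known to be unbounded. This was proved by I. V. Andozhskii and V. M. Tsvetkov for three generators and odd $p$, \cite{AT}, and by L. Bartholdi and M. R. Bush for two generators and $p=3$, \cite{BB}. Both constructions are modelled on three-dimensional $p$-adic analytic groups and give groups of bounded rank. (The rank of a group is the supremum of $d(H)$ over its subgroups $H$.) We have found no earlier result that excludes, for fixed $p$, a bound on the rank of the $p$-groups with trivial multiplier.

We show that, for $p\ge5$, the condition $M(G)=0$ puts no restriction at all on the sections of $G$, i.e. on the quotients of its subgroups: {\it every finite $p$-group is a section of a finite group of the form} (\ref{pres}). This is Theorem \ref{main}.

The Nottingham group contains all finite $p$-groups, \cite{Ca}, and M. Ershov has proved in \cite{Er2} that it is finitely presented for odd $p$. Its finite quotients therefore provide arbitrary sections with a bounded number of relations. However, passing to quotients cannot give a trivial multiplier. If $H$ is a pro-$p$ group and $N\ne1$ is an open normal subgroup contained in $[H,H]$, then $M(H/N)$ maps onto $N/[N,H]\ne0$. So we modify relators instead of adding new ones, and take
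\begin{equation}\label{twist}
\rho_1=r_1\tau_1,\qquad\rho_2=r_2\tau_2 ,
\end{equation}
where $r_1,r_2$ hold in an infinite group $Q$ and the twists $\tau_1,\tau_2$ are close to $1$. Perturbations of this type already appear in \cite{AT} and \cite{BB}. In our case $Q$ is not analytic, and we do not use a presentation of it.\\

Section 2 describes the first order effect of a twist on a commutator word. In Section 3, we give a model of the Lie algebra defined by the leading terms of $r_1,r_2$, and we compute two identities between these terms. Section 4 contains the construction. Subsections 4.1 and 4.2 treat the graded Lie algebra and the finite subgroups of $Q$. The argument is outlined in Subsection 4.3 and carried out in Subsection 4.4, where we obtain nilpotent groups, see Theorem \ref{nilp}. A counting argument, given in Subsection 4.5.1, then leads to Theorem \ref{main} in Subsection 4.5.2. Consequences are collected in Theorem \ref{cons}, Section 5.\\

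Throughout, $p\ge5$. Subgroups of pro-$p$ groups are closed, and generation is understood topologically.

\section{Filtered groups}

\subsection{Definition}

We write $[a,b]=a^{-1}b^{-1}ab$. A {\it filtration} of a group $H$ is a chain of normal subgroups $H=H_1\supset H_2\supset\ldots$ such that $[H_m,H_n]\subset H_{m+n}$. The commutator makes
$$\gr H=\oplus_{m\ge1}\gr_mH,\qquad\gr_mH=H_m/H_{m+1},$$
a graded Lie ring. The class of $a\in H_m$ in $\gr_mH$ is denoted by $[a]_m$, and $a$ has {\it degree} $m$ if this class is not zero. If $H$ is a finitely generated pro-$p$ group filtered by its lower central series, then $\gr H$ is a Lie algebra over $\Z_p$ generated by $\gr_1H$. The free group $F$ always carries this filtration $(F_m)$.

\subsection{Application to twisted words}

Give letters $z_1,\ldots,z_\ell$ positive weights $n_1,\ldots,n_\ell$. Let $\sigma$ be an integral linear combination of iterated Lie brackets in these letters, all of weight $N$. We replace brackets by group commutators, coefficients by exponents, and the sum by a product in some fixed order. The resulting group word $w$ is called a {\it lift} of $\sigma$.

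\begin{lem}\label{variation}
Let $H$ be a filtered group, $\delta\ge1$, $a_i\in H_{n_i}$ and $b_i\in H_{n_i+\delta}$. Set $A=w(a_1,\ldots,a_\ell)$ and $B=A^{-1}w(a_1b_1,\ldots,a_\ell b_\ell)$. Then $A\in H_N$, $B\in H_{N+\delta}$, and
$$[A]_N+\ve[B]_{N+\delta}=\sigma\big([a_1]_{n_1}+\ve[b_1]_{n_1+\delta},\ldots,[a_\ell]_{n_\ell}+\ve[b_\ell]_{n_\ell+\delta}\big)$$
in $\gr H\otimes\Z[\ve]/(\ve^2)$.
\end{lem}

{\it Proof}. The subgroup $\widehat H_m=\{(a,ab):a\in H_m,\ b\in H_{m+\delta}\}$ of $H\times H$ is generated by the elements $(a,a)$ and $(1,b)$. We have
$$[(a,a),(a',a')]=([a,a'],[a,a']),\quad[(a,a),(1,b')]=(1,[a,b']),\quad[(1,b),(1,b')]=(1,[b,b']).$$
If the two entries come from $\widehat H_m$ and $\widehat H_n$, these commutators lie in $\widehat H_{m+n}$, and the last one lies in $\widehat H_{m+n+1}$. So $(\widehat H_m)$ is a filtration of $\widehat H_1$, and $(a,ab)\mapsto[a]_m+\ve[b]_{m+\delta}$ induces a morphism of Lie rings on $\gr\widehat H_1$. It remains to evaluate $w$ at the elements $(a_i,a_ib_i)\in\widehat H_{n_i}$.\fin

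\section{Model of the Lie algebra defined by the Serre relations}

Set
$$s_1=(\ad x)^3y,\qquad s_2=(\ad y)^3x .$$
In this section, $L=\oplus_{m\ge1}L_m$ is a graded Lie algebra over $\Z_p$, generated by $x,y\in L_1$, in which $s_1=s_2=0$. In characteristic zero these relations define the positive part of the loop algebra of $\mathfrak{sl}_2$, \cite{GK}. Over other rings, central terms have to be expected, cf. \cite{Ka}. We prove the statement that we need directly. Define
$$D=\tfrac12\ad[x,y],\quad e_i=D^ix,\quad f_j=(-D)^jy,\quad h_{ij}=[e_i,f_j],\quad h_k=h_{k0},$$
and let $Z$ be the span of the differences $h_{ij}-h_{i+j}$.

\begin{prop}\label{model}
(i) The submodule $Z$ is central. The term $L_{2k+1}$ is spanned by $e_k,f_k$, and $L_{2k+2}$ is spanned by $h_k$ and $Z\cap L_{2k+2}$. Modulo $Z$, the brackets are
\begin{equation}\label{table}
\begin{array}{c}
[e_i,f_j]=h_{i+j},\qquad[h_i,e_j]=2e_{i+j+1},\qquad[h_i,f_j]=-2f_{i+j+1},\\[1mm]
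[e_i,e_j]=[f_i,f_j]=[h_i,h_j]=0 .
\end{array}
\end{equation}

(ii) An ideal of $L$ that contains $\lambda h_k+z$, with $\lambda\in\Z_p$ and $z\in Z$, contains $\lambda L_m$ for all $m\ge2k+3$.
\end{prop}

{\it Proof}. We prove by induction on $n$ the assertions
$$\begin{array}{lll}
[e_i,e_k]=0,\quad[f_i,f_k]=0&\quad(i+k=n),&\quad(A_n)\\[1mm]
[h_{ij},e_k]=2e_{n+1},\quad[h_{ij},f_k]=-2f_{n+1}&\quad(i+j+k=n).&\quad(B_n)
\end{array}$$
Exchanging the roles of $x$ and $y$ exchanges $e_i$ and $f_i$ and turns $h_{ij}$ into $-h_{ji}$. It is thus enough to check the first equation of each line. Assertions $(A_0)$ and $(B_0)$ are clear, and $(A_1)$ holds since $[e_0,e_1]=-\frac12s_1$.

Let $n\ge1$ and assume all assertions of index less than $n$. The derivation $D'=\frac12\ad h_{10}$ then satisfies $D'e_i=e_{i+2}$ and $D'f_i=-f_{i+2}$ for $i\le n-2$.

For $n\ge2$, define a linear map $\alpha$ on the forms of degree $n$ in $\Z_p[\xi,\zeta]$ by $\alpha(\xi^i\zeta^k)=[e_i,e_k]$. Applying $D$ to $(A_{n-1})$ and $D'$ to $(A_{n-2})$, we find that $\alpha$ vanishes on the multiples of $\xi+\zeta$ and of $\xi^2+\zeta^2$. As $2$ is invertible, the ideal generated by these two forms contains all quadratic forms. Hence $\alpha=0$, which is $(A_n)$.

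Now define $\beta$ on the forms of degree $n$ in $\Z_p[\xi,\eta,\zeta]$ by
$$\beta(\xi^i\eta^j\zeta^k)=[[e_i,f_j],e_k]-2e_{n+1}.$$
The definition of $e_{n+1}$ gives $\beta(\zeta^n)=0$. Since $e_0$ and $e_n$ commute, $\beta(\xi^n)=0$ as well. Applying $D$ to $(B_{n-1})$, we see that $\beta$ vanishes on the multiples of $\xi-\eta+\zeta$, so we may substitute $\eta=\xi+\zeta$. This settles the case $n=1$. For $n\ge2$, we apply $D'$ to $(B_{n-2})$ and get, for every monomial $\mu$ of degree $n-2$,
$$-2\beta(\xi\zeta\mu)=\beta\big((\xi^2-\eta^2+\zeta^2)\mu\big)=[h_{10},e_{n-1}]-2e_{n+1}=\beta(\xi\zeta^{n-1}).$$
The choice $\mu=\zeta^{n-2}$ gives $3\beta(\xi\zeta^{n-1})=0$. As $6$ is invertible, all $\beta(\xi\zeta\mu)$ vanish. So $\beta=0$, which is $(B_n)$.

By $(B_n)$, the elements of $Z$ commute with $x$ and $y$, hence are central. The span of the $e_i,f_j,h_{ij}$ is stable under $\ad x$ and $\ad y$, so it is $L$. The only bracket of (\ref{table}) not yet obtained is $[h_i,h_j]=2h_{i+j+1,0}-2h_{j,i+1}$, which lies in $Z$. This proves (i).

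For (ii), the brackets of $\lambda h_k+z$ with $x$ and $y$ are $2\lambda e_{k+1}$ and $-2\lambda f_{k+1}$. They span $\lambda L_{2k+3}$, and $L_{m+1}=[L_1,L_m]$ for all $m$.\fin

We now give the letters $x,y,u,v$ the weights $1,1,4,4$. For a Lie polynomial $\sigma(x,y,u,v)$ and $a,b\in L/Z$, let $\partial\sigma(a,b)\in L/Z$ be the coefficient of $\ve$ in $\sigma(x,y,\ve a,\ve b)$.

\begin{prop}\label{syzygy}
There are integral combinations $\sigma_1,\sigma_2$ of Lie brackets of weight $9$, each bracket containing $u$ or $v$, such that $\sigma_i(x,y,s_1,s_2)=0$ in the free Lie ring on $x,y$, and such that, for all $k\ge0$,
$$\partial\sigma_1(f_k,0)=72\,h_{k+2},\qquad\partial\sigma_1(0,e_k)=0,\qquad\partial\sigma_2(0,e_k)=-72\,h_{k+2}.$$
\end{prop}

{\it Proof}. Put $Y_i=(\ad x)^iy$ for $i\le2$ and $Y_i=(\ad x)^{i-3}u$ for $i\ge3$. Define
$$\sigma_1=(\ad x)^5v+\sum_{\substack{i+j+m=6\\ j<m}}\frac{5!\,(m-j)}{i!\,j!\,m!}\,[Y_i,[Y_j,Y_m]],\qquad\sigma_2(x,y,u,v)=\sigma_1(y,x,v,u).$$
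Each term of the sum has an index at least $3$. For $u=s_1$, we have $Y_i=(\ad x)^iy$ for all $i$. The sum is then the Leibniz expansion of $(\ad x)^5[Y_0,[Y_0,Y_1]]=-(\ad x)^5s_2$, with the terms in $[Y_j,Y_m]$ and $[Y_m,Y_j]$ collected. So the coefficients are integers and $\sigma_i(x,y,s_1,s_2)=0$.

The equation $\partial\sigma_1(0,e_k)=(\ad x)^5e_k=0$ is clear. Let $e,f,h$ be the standard basis of $\mathfrak{sl}_2$. Table (\ref{table}) is that of the elements $et^i$, $ft^{j+1}$, $ht^{k+1}$ of $\mathfrak{sl}_2(\Z_p[t])$. To compute $\partial\sigma_1(f_k,0)$, we may omit the powers of $t$, which are determined by the degree. Then
$$(Y_0,\ldots,Y_6)=(f,\ h,\ -2e,\ \ve f,\ \ve h,\ -2\ve e,\ 0).$$
The triples of indices $\{0,0,6\}$, $\{0,3,3\}$ and $\{1,1,4\}$ contribute nothing. The other triples give the following coefficients of $\ve$, the terms being ordered by increasing outer index $i$:
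$$\begin{array}{ll}
\{1,2,3\}:&10\,(0+8h+4h)=120h,\\[1mm]
\{0,2,4\}:&\frac52\,(-8h-16h+0)=-60h,\\[1mm]
\{0,1,5\}:&16h+0-4h=12h .
\end{array}$$
The total is $72h$. The formula for $\sigma_2$ follows by exchanging the roles of $x$ and $y$.\fin

{\bf Remark}. The integer $72$ is a unit of $\Z_p$. From now on, we fix lifts $w_1,w_2$ of $\sigma_1,\sigma_2$. Both words belong to the normal closure of $u$ and $v$.

\section{Balanced presentations close to Ershov's group}

The Nottingham group $\cN$ is the pro-$p$ group of the series $X+a_2X^2+\ldots\in\F_p[[X]]$ under composition. The subgroup $Q$ used below is the case $s=r=1$ of the groups $\mathcal Q^1(s,r)$ introduced by Ershov in \cite{Er1}, where their relation with $\mathfrak{sl}_2$ can also be found. We verify the properties that we need.

\subsection{Computation of the graded Lie algebra of $Q$}

Let $\mathcal O$ be the ring of $2\times2$ matrices over $\F_p[[T]]$ whose upper right entry is divisible by $T$. Set
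$$\mathbf e=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad\mathbf f=\begin{pmatrix}0&T\\0&0\end{pmatrix},\qquad\cJ=(\mathbf e+\mathbf f)\mathcal O=\mathcal O(\mathbf e+\mathbf f),$$
so that $\cJ^2=T\mathcal O$. Let $I_m$ be the set of matrices of determinant $1$ in $1+\cJ^m$. For $A\in I_m$, the possible values of $A-1$ modulo $\cJ^{m+1}$ form the vector space with basis
\begin{equation}\label{basis}
T^k\mathbf e,\ T^k\mathbf f\quad(m=2k+1),\qquad T^k[\mathbf e,\mathbf f]=T^{k+1}\operatorname{diag}(-1,1)\quad(m=2k+2).
\end{equation}
Under the matrix bracket, these elements multiply as $e_k,f_k,h_k$ in (\ref{table}).

To $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in I_1$ we attach the series
$$g_A(X)=\frac{a(X^p)X+b(X^p)}{c(X^p)X+d(X^p)}\in\cN,$$
and we set $Q_m=\{g_A:A\in I_m\}$ and $Q=Q_1$.

\begin{prop}\label{grQ}
The set $Q$ is a subgroup of $\cN$, generated by $X/(1+X)$ and $X+X^p$. Its lower central series is $(Q_m)$. The maps $g_A\mapsto A-1$ identify $\gr Q$ with the Lie algebra over $\F_p$ with basis (\ref{basis}).
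\end{prop}

{\it Proof}. Since $1,X,X^2$ are linearly independent over $\F_p((X^p))$, the series $g_A$ determines $A$ up to a scalar, and this scalar is $1$ because $A\in I_1$. As $g_B(X)^p=g_B(X^p)$, we have
$$g_A\circ g_B=g_{A*B},\qquad A*B=A(g_B(T))\,B(T).$$
So each $Q_m$ is a closed subsemigroup of the pro-$p$ group $\cN$, hence a subgroup.

Let $B\in I_n$ have entries $a,b,c,d$. The formula $g_B(X)-X=(b+(a-d)X-cX^2)/(cX+d)$ shows that $g_B(T)\in T(1+T^\ell\F_p[[T]])$, where $\ell=pk+1$ if $n=2k+1$, and $\ell=p(k+1)$ if $n=2k+2$. In both cases $2\ell>n$. Substituting $g_B(T)$ for $T$ changes an element of $\cJ^m$ by an element of $T^\ell\cJ^m=\cJ^{m+2\ell}$. Therefore
\begin{equation}\label{star}
A*B\equiv AB\pmod{\cJ^{m+n+1}}\qquad(A\in I_m,\ B\in I_n).
\end{equation}
In particular, $g_A\mapsto A-1$ is a morphism from $Q_m$ to $\cJ^m/\cJ^{m+1}$ with kernel $Q_{m+1}$. Equation (\ref{star}) also gives $U*C-U\equiv C-1$ modulo $\cJ^{j+1}$, for all $U\in I_1$, $j\ge1$ and $C\in I_j$. Hence $U*C-U$ and $C-1$ have the same $\cJ$-adic leading term.

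Take $A\in I_m$, $B\in I_n$, $g_C=[g_A,g_B]$ and $U=B*A$. Then
$$U*C-U=A*B-B*A\equiv[A-1,B-1]\pmod{\cJ^{m+n+1}}.$$
So $(Q_m)$ is a filtration and $\gr Q$ is as stated. This Lie algebra is generated by $\mathbf e$ and $\mathbf f$, which are the classes of $X/(1+X)$ and $X+X^p$. The remaining assertions follow by successive approximation.\fin

Let $\pi:F\to Q$ send $x$ to $X/(1+X)$ and $y$ to $X+X^p$, and let $R$ be its kernel. We have $\pi(F_m)=Q_m$. From now on, $L$ is the quotient of $\gr F$ by the ideal generated by $s_1,s_2$. By Propositions \ref{model} and \ref{grQ}, $\pi$ induces a surjection $L\to\gr Q$, and
\begin{equation}\label{kernel}
\ker(L\to\gr Q)=pL+Z .
\end{equation}

\subsection{Finite subgroups of $Q$}

The group $Q$ contains all series $X+b(X^p)$ with $b(0)=0$, i.e. all elements of $\cN$ with derivative $1$.

\begin{prop}\label{finsub}
Every finite $p$-group $P$ embeds in $\{g\in\cN:g'=1\}$, hence in $Q$.
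\end{prop}

{\it Proof}. Let $N=|P|>1$. By a theorem of Leedham-Green and Weiss, which rests on work of Witt, every finite $p$-group embeds in $\cN$, see \cite{Ca}. So assume $P\subset\cN$. For $g\ne1$, let $b_g+1$ be the $X$-adic valuation of $g(X)-X$, and set $B=\sum_{g\ne1}b_g$.

The series $t=\prod_{g\in P}g(X)$ has valuation $N$ and satisfies $t\circ g=t$ for all $g\in P$. By Weierstrass preparation, $t(Y)-t(X)$ is the product of $\prod_{g\in P}(Y-g(X))$ and a unit of $\F_p[[X,Y]]$. Differentiating in $Y$ and setting $Y=X$, we find that $t'$ has valuation $B+N-1$. A derivative has no term with exponent $\equiv-1\pmod p$, so $p$ does not divide $B$.

For $\ell\ge1$ prime to $p$, the standard map $g\mapsto g(X^\ell)^{1/\ell}$ is an injective endomorphism of $\cN$ that multiplies every $b_g$ by $\ell$. Choosing $\ell$ with $\ell B\equiv1-N\pmod{pN}$, and replacing $P$ by its image, we may assume that
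$$B=1-jN,\qquad j\in\Z,\quad j\equiv1\pmod p .$$
The Laurent series $\theta=t^j$ is invariant under $P$, and $\theta'=jt^{j-1}t'$ has valuation $N(j-1)+B+N-1=0$. Collecting the terms with exponent prime to $p$, we can thus write $\theta=cU+V$, with $c\in\F_p^*$, $U\in\cN$ and $V\in\F_p((X^p))$. As $V'=0$, differentiation of $\theta\circ g=\theta$ gives $(U\circ g)'=U'$. By the chain rule, $U\circ g\circ U^{-1}$ has derivative $1$ for every $g\in P$.\fin

\subsection{Outline}

We will choose $r_1,r_2\in R$ with leading terms $s_1,s_2$, and twist $r_2$ by an element $\tau$ of degree $4+\delta$. The group $G(r_1,r_2\tau)$ still maps onto $Q/Q_{4+\delta}$. By Proposition \ref{model}, it is nilpotent as soon as one of its relations has a leading term that is non-zero in $\gr Q$. So we look for a relation $b$ such that $b$ and $\pi(b)$ have the same degree.

For the relator $r_2\tau$, these degrees differ by $\delta$. The word $w_2$ provides a relation for which they differ by less than $\delta$. Its leading term may lie in the kernel (\ref{kernel}), and then has to be removed. One commutator removes the part in $Z$. The part in $pL$ is removed with the help of the word $w_1$, provided that $r_1$ is suitably chosen. Each such step lowers the difference of the two degrees, until it vanishes.

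\subsection{Computation through the lower central series}

\begin{lem}\label{choice}
There are $r_1,r_2\in R\cap F_4$, with $[r_i]_4=s_i$, such that $w_1(x,y,r_1,r_2)$ lies in $F_{10}$ and its class in $L_{10}$ has the form $\lambda h_4+z$, with $\lambda\in p\Z_p^*$ and $z\in Z$.
\end{lem}

{\it Proof}. Since $\pi(F_{m+1})=Q_{m+1}$, every element of the kernel of $\gr_mF\to\gr_mQ$ is the class of an element of $R\cap F_m$. So we can choose $r_i\in R\cap F_4$ with $[r_i]_4=s_i$. By Lemma \ref{variation} and Proposition \ref{syzygy}, $w_1(x,y,r_1,r_2)$ lies in $R\cap F_{10}$. By (\ref{kernel}), its class in $L_{10}$ can be written $\lambda h_4+z$ with $\lambda\in p\Z_p$.

If $\lambda\in p^2\Z_p$, take $\varphi\in R\cap F_5$ with class $pf_2$ in $L_5$, and replace $r_1$ by $r_1\varphi$. Lemma \ref{variation}, with $\delta=1$, shows that the class changes modulo $Z$ by $\partial\sigma_1(pf_2,0)=72p\,h_4$. The new coefficient $\lambda+72p$ lies in $p\Z_p^*$.\fin

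\begin{theo}\label{nilp}
Let $r_1,r_2$ be as in Lemma \ref{choice}. Let $k\ge3$, and let $\tau\in F_{2k+1}$ have class $e_k$ in $L$. Then the pro-$p$ group $G(r_1,r_2\tau)$ is nilpotent and maps onto $Q/Q_{2k+1}$.
\end{theo}

{\it Proof}. Write $2k+1=4+\delta$, so that $\delta\ge3$, and set $S=\langle\!\langle r_1,r_2\tau\rangle\!\rangle$. As $\pi(S)\subset Q_{2k+1}$, only nilpotency has to be proved.

\begin{enumerate}
\item {\it Two relations}. Set $g_i=w_i(x,y,r_1,r_2\tau)\in S$. Since $\sigma_i(x,y,s_1,s_2)=0$, both $g_i$ lie in $F_{10}$. By Lemma \ref{variation}, $g_1$ and $w_1(x,y,r_1,r_2)$ agree modulo $F_{9+\delta}\subset F_{11}$. So $g_1$ has class $\lambda h_4+z$ in $L_{10}$, with $\lambda\in p\Z_p^*$.

On the other hand, $\pi(g_i)=w_i(\pi(x),\pi(y),1,\pi(\tau))$. Lemma \ref{variation}, applied in $Q$, shows that this element lies in $Q_{9+\delta}$ and that its class is the image of $\partial\sigma_i(0,e_k)$. By Proposition \ref{syzygy},
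\begin{equation}\label{images}
\pi(g_1)\in Q_{10+\delta},\qquad\pi(g_2)\mbox{ has degree }9+\delta .
\end{equation}

\item {\it Corrections}. Define
$$S_m=\{c\in S\cap F_m:\pi(c)\in Q_{m+\delta}\},$$
and let $\mathfrak a_m$ be the image of $S_m$ in $\gr_mF$. The $S_m$ are closed subgroups and $[F,S_m]\subset S_{m+1}$, so $\mathfrak a=\oplus_m\mathfrak a_m$ is an ideal of $\gr F$. We have $r_1,r_2\tau\in S_4$ and, by (\ref{images}), $g_1\in S_{10}$. Thus $\mathfrak a$ contains $s_1$, $s_2$ and $[g_1]_{10}$. By Proposition \ref{model}(ii),
\begin{equation}\label{correct}
\mbox{for $m\ge11$, $\mathfrak a_m$ contains the full preimage of $pL_m$ in $\gr_mF$.}
\end{equation}

\item {\it Descent}. Call a pair of integers $(m,n)$ {\it attained} if $10\le m\le n<m+\delta$ and if there is $b\in S\cap F_m$ such that $\pi(b)$ has degree $n$. By (\ref{images}), the pair $(10,9+\delta)$ is attained by $g_2$. We claim that, if $(m,n)$ is attained and $m<n$, then $(m+2,n+1)$ is attained.

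Let $b$ be as in the definition. Table (\ref{table}) shows that no non-zero homogeneous element of $\gr Q$ commutes with both generators. So there is $a\in\{x,y\}$ such that $\pi([a,b])$ has degree $n+1$. Since $m<n$, the class of $b$ in $L_m$ belongs to the kernel $pL+Z$. As $Z$ is central, the class of $[a,b]$ in $L_{m+1}$ belongs to $pL_{m+1}$. By (\ref{correct}), there is $c\in S_{m+1}$ such that
$$b'=[a,b]\,c^{-1}\in S\cap F_{m+2}.$$
Now $\pi(c)\in Q_{m+1+\delta}\subset Q_{n+2}$, because $n<m+\delta$. Hence $\pi(b')$ has degree $n+1$. The required inequalities hold for $(m+2,n+1)$, and the claim follows.

\item {\it Conclusion}. Each step lowers $n-m$ by one, so some pair $(n,n)$ is attained. The class in $L_n$ of the corresponding $b\in S$ is then non-zero in $\gr Q$.

The graded Lie algebra of the lower central series of $F/S$ is a quotient of $L$, and this class lies in the kernel. After a bracket with $x$ or $y$ if $n$ is odd, we find in the kernel an element $\mu h_j+z'$, with $\mu\in\Z_p^*$ and $z'\in Z$. By Proposition \ref{model}(ii), the kernel contains $L_m$ for all $m\ge2j+3$. So the lower central series of the pro-$p$ group $F/S$ becomes stationary, and $F/S$ is nilpotent.\fin
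\end{enumerate}

\subsection{Passage to finite groups}

The groups of Theorem \ref{nilp} are infinite, since their abelianization is $\Z_p^2$. We therefore twist the relators once more.

\subsubsection{General results}

We use the following standard facts, see \cite{DDMS}. For odd $p$, a pro-$p$ group $H$ is {\it powerful} if $[H,H]\subset H^p$. A finitely generated pro-$p$ group is $p$-adic analytic if and only if it has an open normal powerful subgroup. Finitely generated nilpotent pro-$p$ groups are analytic, and so are quotients of analytic groups. Finally, every infinite finitely generated pro-$p$ group has a {\it just infinite} quotient, i.e. an infinite quotient whose non-trivial normal subgroups are all open.

The next lemma is known, cf. \cite{KLP}.

\begin{lem}\label{countable}
Up to isomorphism, there are only countably many just infinite $p$-adic analytic pro-$p$ groups.
\end{lem}

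{\it Proof}. Let $\Gamma$ be such a group and $\mathfrak g$ its Lie algebra over $\Q_p$. If $\mathfrak g$ is not semisimple, it has a non-zero abelian ideal stable under all automorphisms. Then $\Gamma$ has a non-trivial abelian normal subgroup, so it is an extension of a finite group $H$ by a $\Z_pH$-lattice. For each $H$ there are finitely many lattices of each rank, by the Jordan--Zassenhaus theorem, and each of them has finite $H^2$.

If $\mathfrak g$ is semisimple, the kernel of the adjoint representation is not open, hence is trivial. Since $\dim\Aut\mathfrak g=\dim\mathfrak g$, the group $\Gamma$ is a compact open subgroup of $\Aut\mathfrak g$. There are finitely many semisimple Lie algebras over $\Q_p$ in each dimension, see \cite[Chapter III, \S4]{Se}, and a second countable group has only countably many compact open subgroups.\fin

The count in the following proof is the usual one for random presentations, see \cite{DT} and \cite{BE}. Countability is used in the same way by Ahlqvist and Pink, \cite[Section 5]{AP}, for certain Schur $\sigma$-groups.

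\begin{prop}\label{generic}
The pairs $(\rho_1,\rho_2)\in F^2$ for which $G(\rho_1,\rho_2)$ is $p$-adic analytic form an open set. For Haar-almost every pair in this set, $G(\rho_1,\rho_2)$ is finite.
\end{prop}

{\it Proof}. Let $S=\langle\!\langle\rho_1,\rho_2\rangle\!\rangle$, and let $N/S$ be an open normal powerful subgroup of $F/S$. The subgroup $N^*=N^p[[N,N],N]$ is open and normal in $F$. Take $\rho_i'\in\rho_iN^*$ and $S'=\langle\!\langle\rho_1',\rho_2'\rangle\!\rangle$. Then $S'\subset N$ and
$$[N,N]\subset N^pS\subset N^pS'\,[[N,N],N].$$
The second and third terms of the lower central series of $N/N^pS'$ thus coincide, and this pro-$p$ group is abelian. So $N/S'$ is powerful, which proves openness.

Let $H$ be a finite $p$-group. There are at most $|H|^2/|\Aut H|$ normal subgroups $K$ of $F$ with $F/K\simeq H$, and each $K\times K$ has measure $|H|^{-2}$ in $F^2$. So the probability that $G(\rho_1,\rho_2)$ maps onto $H$ is at most $1/|\Aut H|$.

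If $\Gamma$ is a just infinite pro-$p$ group, then $|\Aut H|$ is unbounded as $H$ runs through the finite quotients of $\Gamma$. Otherwise the index of the center of $H$ would be bounded, and so would $|[H,H]|$, by Schur's theorem. Then $[\Gamma,\Gamma]$ would be finite, hence trivial, and $\Gamma\simeq\Z_p$. But $|\Aut(\Z/p^n\Z)|$ is unbounded.

It follows that $G(\rho_1,\rho_2)$ maps onto a given $\Gamma$ with probability zero. By Lemma \ref{countable}, it almost surely has no just infinite analytic quotient. An analytic pro-$p$ group without such a quotient is finite.\fin

\subsubsection{Application to the quotients of $Q$}

\begin{theo}\label{main}
Let $p\ge5$.
\begin{enumerate}
\item Every finite quotient of $Q$ is a quotient of a finite $p$-group $G$ with $d(G)=r(G)=2$.
\item Every finite $p$-group is a section of a finite two-generator $p$-group with trivial Schur multiplier.
\end{enumerate}
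\end{theo}

{\it Proof}. It suffices to treat the quotients $Q/Q_n$, $n\ge2$. Choose $k\ge3$ with $2k+1\ge n$. By Theorem \ref{nilp}, the pair $(r_1,r_2\tau)$ defines an analytic group, and both its entries lie in the open subgroup $\pi^{-1}(Q_n)$. Non-empty open subsets of $F^2$ have positive measure. So Proposition \ref{generic} provides $\rho_1,\rho_2\in\pi^{-1}(Q_n)$ such that $G=G(\rho_1,\rho_2)$ is finite. This group maps onto $Q/Q_n$, hence $d(G)=2$. As $r(G)\le2$, Equation (\ref{mult}) gives $r(G)=2$ and $M(G)=0$.

By Proposition \ref{finsub}, a finite $p$-group $P$ embeds in $Q$, hence in $Q/Q_n$ for large $n$. Its preimage in $G$ is a subgroup that maps onto $P$.\fin

\section{Rank and laws of $p$-groups with trivial multiplier}

Let $\mathcal C_p$ be the class of finite two-generator $p$-groups with trivial Schur multiplier. By Theorem \ref{main}, a property that passes to subgroups and quotients holds throughout $\mathcal C_p$ only if it holds for all finite $p$-groups.

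\begin{theo}\label{cons}
Let $p\ge5$.
\begin{enumerate}
\item The groups in $\mathcal C_p$ have unbounded rank. Their abelian normal subgroups also have unbounded rank.
\item No non-trivial group word is a law in all groups of $\mathcal C_p$. In particular, these two-generator groups have unbounded derived length.
\end{enumerate}
\end{theo}

{\it Proof}. For the rank, apply Theorem \ref{main} to elementary abelian groups. The statement on normal subgroups then follows from a theorem of Thompson, \cite[III.12.3]{Hu}: if $p$ is odd and every abelian normal subgroup of a finite $p$-group is generated by $k$ elements, then every subgroup is generated by $k(k+1)/2$ elements. Assertion 2 holds because free groups are residually finite $p$-groups.\fin

{\bf Remark}. Three questions are not settled here. The primes $2$ and $3$ are excluded, since we invert $6$ in Section 3. The given $p$-group is obtained as a section of $G$, and we do not claim that it lifts to a subgroup. Lastly, (\ref{pres}) is a pro-$p$ presentation, and we do not know whether our groups have abstract presentations with two generators and two relations.

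\end{document}
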